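\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newcommand{\Proof}{\noindent{\bf Proof }\ }
\newcommand{\ProofOf}[1]{\noindent{\bf Proof of #1 }\ }
\newcommand{\qed}{\hfill$\square$\bigskip}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathsf L}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Strong Gaussian approximation of the local times\\ of Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
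\maketitle

\begin{abstract}
Let $L^x_{\tau(t)}$ be the local times of a recurrent Markov process at the inverse local time of a point. We couple this field with a Gaussian process $B_t(x)$ so that $\sup_x|L^x_{\tau(t)}-t-B_t(x)|=O(\log t)$ almost surely. The rate is optimal. Symmetry is not required, and the hypothesis is necessary and sufficient for symmetric and sectorial processes. When the metric entropy is polynomial, the rate $O(\log^5t)$ holds with no restriction on the asymmetry. As a consequence, permanental processes with non-symmetric kernels are coupled with squares of Gaussian processes.

These results come from inequalities for finite Markov chains with absolute constants. For random walk on any finite graph, the smallest possible error up to time $T$ is of order $t_{\rm cov}+t_{\rm hit}\log(T/t_{\rm hit})$.
\end{abstract}

\section{Introduction}

Let $X$ be a Borel right process started at a point $0$. Let $S$ be a countable set of states containing $0$ and at least one other point. Assume that each point of $S$ is regular for itself and that $P^x(T_y<\infty)=1$ for $x,y\in S$, where $T_y$ is the hitting time of $y$. Let $L^x$ be the local time at $x$ and $\tau(t)=\inf\{s:L^0_s>t\}$. We normalize the local times by $EL^x_{\tau(t)}=t$ and set
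\[
u(x,y)=E^xL^y_{T_0}.
\]
Let $\eta$ and $B$ be the centered Gaussian processes with
\[
E\eta_x\eta_y=u(x,y)+u(y,x),\qquad EB_t(x)B_{t'}(y)=(t\wedge t')E\eta_x\eta_y,
\]
with $B$ continuous in $t$. Put $d(x,y)=\|\eta_x-\eta_y\|_2$. Given a coupling of the local times with $B$, its error is
\begin{equation}\label{error}
\EE_t(x)=L^x_{\tau(t)}-t-B_t(x).
\end{equation}

When $u$ is symmetric, the generalized second Ray--Knight theorem \cite{EKMRS} states that
\begin{equation}\label{RK}
\{L^x_{\tau(t)}+\eta_x^2/4\}\stackrel{law}{=}\{(\sqrt t+\eta_x/2)^2\},
\end{equation}
with $\eta$ independent of $X$. Thus, for one fixed $t$, the local times are Gaussian up to an error of the size of $\eta^2$. Identities of this kind underlie the theory in \cite{book} and the estimates of cover times in \cite{DLP}.

Without symmetry the Gaussian squares are replaced by permanental processes \cite{EK09} or by complex measures \cite{LJ,DA}, which are harder to use. Marcus and Rosen \cite{MR} prove a Sudakov type inequality for permanental processes. One of their aims is to explain why these processes behave like Gaussian squares, and they suggest a comparison with the Gaussian process whose covariance is the symmetrized kernel. Eisenbaum and Kaspi \cite{EK07} obtain this Gaussian process from a central limit theorem for $L_{\tau(t)}$; see \cite{AMZ} for the symmetric case. Fitzsimmons and Rosen \cite{FR} find Gaussian Ray--Knight theorems for a special non-symmetric class, the rebirthed processes.

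We show that local times are Gaussian up to a very small error, without symmetry and for all $t$ simultaneously. The asymmetry is measured by the metric
\begin{equation}\label{dbar}
\bar d(x,y)=2\sup\Big\{\sum_{x'}\big(u(x,x')-u(y,x')\big)b_{x'}:\ E\Big(\sum_{x'}b_{x'}\eta_{x'}\Big)^2\le1\Big\},
\end{equation}
where $b$ is finitely supported. We always have $d\le\bar d$, with equality if $u$ is symmetric. By a seminorm we mean a functional $\|f\|=\sup_i|\nu_i(f)|$, where $\nu_1,\nu_2,\ldots$ are finitely supported signed measures on $S$. Examples are the uniform norm $\|\cdot\|_\infty$ and the seminorms defined by moduli of continuity.

\begin{theorem}\label{th-main}
Suppose that there is a centered, almost surely bounded Gaussian process $\zeta$ on $S$ with
\begin{equation}\label{hyp}
\bar d(x,y)\le\|\zeta_x-\zeta_y\|_2,\qquad x,y\in S.
\end{equation}
Then there is a coupling for which
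\begin{equation}\label{rate}
\sup_{x\in S}|L^x_{\tau(t)}-t-B_t(x)|=O(\log t)\qquad\mbox{a.s., as }t\to\infty.
\end{equation}
The same coupling gives $\|\EE_t\|=O(\log t)$ a.s.\ for every seminorm with $\|\eta\|<\infty$ a.s. No coupling gives $o(\log t)$ in (\ref{rate}).
\end{theorem}

If $u$ is symmetric, or satisfies the sector condition $(a^Tub)^2\le C(a^Tua)(b^Tub)$, then $\bar d\le C'd$, and (\ref{hyp}) says that $\eta$ is bounded. This is also necessary for (\ref{rate}), since local times are non-negative and an unbounded $B_t$ is unbounded below.

At the price of a higher power of the logarithm, we need no control of the asymmetry.

\begin{theorem}\label{th-gen}
Suppose that for some $C,p$ and all $0<\epsilon\le1$, $S$ is covered by $C\epsilon^{-p}$ balls of $d$-radius $\epsilon$. Then there is a coupling with $\|\EE_t\|_\infty=O(\log^5t)$ a.s.
\end{theorem}

For a single $x$, (\ref{rate}) is the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT}. For finite $S$ it follows from \cite{Z}, with constants that depend on the dimension and on the law. Merlev\`ede and Rio \cite{MeR} obtain the logarithmic rate for one additive functional of a geometrically ergodic chain. For dependent vectors in a fixed dimension see Li and Wu \cite{LW}. For fields of local times, the strong approximations known to us have errors that are powers of $t$; see \cite{CCFR} for Brownian motion and \cite{EF} for other Markov processes. (Those papers also replace the clock $L^0$ by an independent one, which we do not do.)

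Both theorems follow from inequalities for finite chains. Let $V$ be a finite set with $|V|\ge2$, and consider an irreducible chain on $V$ whose jump rates are balanced:
\[
\sum_yw_{xy}=\sum_yw_{yx},\qquad x\in V.
\]
Its local times $L^x$ are its occupation times. A chain with arbitrary rates $q_{xy}$ and invariant law $\pi$ takes this form after a time change: put $w_{xy}=\pi_xq_{xy}$ and divide the time spent at $x$ by $\pi_x$.

Fix a probability measure $\mu$ on $V$, start at a point $0$ with $\mu_0>0$, and let $\tau(t)=\inf\{s:\sum_x\mu_xL^x_s>t\}$. The choice $\mu=\delta_0$ gives inverse local time, and $\mu=\pi$ gives the real time of the original chain.

Let $H$ be the Hilbert space of functions on $V$ modulo constants, with
\[
|v|^2=\sum_{x,y}w_{xy}(v(x)-v(y))^2,\qquad\mbox{and put}\quad Av(x)=\sum_yw_{xy}(v(x)-v(y)).
\]
The range of $A$ consists of the functions with sum zero. Define $g_x,e_x\in H$ by
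\[
Ag_x=\delta_x-\mu,\qquad \ip{e_x,v}=v(x)-v(0).
\]
For a standard normal vector $G$ in $H$ put $\eta_x=\ip{G,g_x}$ and $\zeta_x=2\ip{G,e_x}$. Thus $\zeta$ is a multiple of the free field of the symmetrized rates. Let $d$ and $\bar d$ be the $L^2$ metrics of $\eta$ and $\zeta$, and define $B$ and $\EE$ as before. When $\mu=\delta_0$ these definitions agree with the earlier ones (Lemma \ref{lem-g}). Write $\osc f=\sup f-\inf f$ and
\begin{equation}\label{param}
\gamma=E\osc\eta,\quad\sigma=\sup d,\quad\bar\gamma=E\osc\zeta,\quad\bar\sigma=\sup\bar d,\quad z_T=\log(3+T/\sigma^2).
\end{equation}

\begin{theorem}\label{th-fin}
There are absolute constants $c,C>0$ with the following properties.

(i) For $T>0$ and $z\ge z_T$ there is a coupling such that
\begin{equation}\label{up1}
P\Big(\sup_{t\le T}\|\EE_t\|_\infty>C(\gamma+\sigma\sqrt z)(\bar\gamma+\bar\sigma\sqrt z)\Big)\le e^{-z}
\end{equation}
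and, for every seminorm,
\begin{equation}\label{up2}
P\Big(\sup_{t\le T}\|\EE_t\|>Cz\,\bar\gamma\,E\|\eta\|\Big)\le e^{-z}.
\end{equation}

(ii) If $T\ge\gamma^2$, every coupling satisfies
\[
P\Big(\sup_{t\le T}\|\EE_t\|_\infty\ge c(\gamma^2+\sigma^2z_T)\Big)\ge c.
\]
\end{theorem}

\begin{theorem}\label{th-all}
Let $\mu=\delta_0$. For $T>0$ and $z\ge z_T+\log|V|$ there is a coupling such that, with $C$ an absolute constant,
\[
P\Big(\sup_{t\le T}\|\EE_t\|_\infty>C\sigma^2z^5\Big)\le e^{-z}.
\]
\end{theorem}

\begin{example}{\rm
Consider the rate one random walk on a finite connected weighted graph, with $\mu=\pi$. Here $d=\bar d$, and $d^2$ is twice the commute time. Hence $\sigma^2$ is comparable to the maximal hitting time $t_{\rm hit}$. By \cite{DLP}, $\gamma^2$ is comparable to the cover time $t_{\rm cov}$. The two parts of Theorem \ref{th-fin} therefore match. For $T\ge Ct_{\rm cov}$, the best uniform approximation of the occupation density by a Brownian motion on $[0,T]$ has an error of order
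\[
t_{\rm cov}+t_{\rm hit}\log(T/t_{\rm hit}).
\]
}\end{example}

For L\'evy processes, (\ref{hyp}) can be checked from the real part of the exponent alone.

\begin{corollary}\label{cor-levy}
Let $X$ be a recurrent real L\'evy process with $Ee^{i\lambda X_s}=e^{-s\psi(\lambda)}$. Suppose that ${\rm Re}\,\psi(\lambda)\ge|\lambda|(\log|\lambda|)^{2+\delta}$ for some $\delta>0$ and all large $|\lambda|$. Then for each $a>0$ there is a coupling with
\[
\sup_{|x|\le a}\big|L^x_s-L^0_s-B_{L^0_s}(x)\big|=O(\log L^0_s)\qquad\mbox{a.s., as }s\to\infty.
\]
\end{corollary}

This includes Brownian motion and all strictly stable processes of index greater than one.

Recall that $Y$ is $\alpha$-permanental with kernel $k$ if $Ee^{-\sum a_xY_x}=\det(I+k\diag(a))^{-\alpha}$ for finitely supported $a\ge0$. The next result compares $Y$ with a Gaussian square. The constants in (\ref{param}) now refer to $S$ and to the process $\zeta$ in (\ref{hyp}).

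\begin{corollary}\label{cor-perm}
Assume (\ref{hyp}), and let $Y$ be $\alpha$-permanental with kernel $u+\kappa$, where $\kappa>0$ is a constant. For $t>0$ and $z\ge z_t$, the law of $Y$ given $Y_0=t$ can be coupled with $\eta$ so that
\[
P\Big(\sup_{x\in S}\big|Y_x-(\sqrt t+\eta_x/2)^2\big|>C_\alpha(\gamma+\sigma\sqrt z)(\bar\gamma+\bar\sigma\sqrt z)\Big)\le e^{-z}.
\]
\end{corollary}

For $\alpha=1/2$ and $Y_0$ independent of $\eta$, the process $(\sqrt{Y_0}+\eta/2)^2$ is, in law, half the square of the Gaussian process with covariance $\kappa+(u+u^T)/2$. This is the comparison process suggested in \cite{MR}.

We do not know the best rate when (\ref{hyp}) fails, and the exponent $5$ is unlikely to be optimal. We do not address the conjecture in \cite{EK07} that continuity of the local times implies that of $\eta$.

In Section \ref{sec-rep} the local times are represented by a continuous martingale. Section \ref{sec-cor} contains the main step, a deterministic lemma that modifies the integrand of this martingale, using only the past, so as to make it Gaussian. Theorem \ref{th-fin} is proved in Section \ref{sec-fin} and Theorem \ref{th-all} in Section \ref{sec-all}. The remaining results are proved in Section \ref{sec-inf}. Martingale and chaining inequalities are collected in the Appendix. Standard facts about Gaussian processes can be found in \cite{LT}.

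\section{Representation of local times}\label{sec-rep}

Except in Section \ref{sec-inf}, we work with a finite chain, and $c,C$ are absolute constants. For symmetric operators we write $q[v]=\ip{v,qv}$, and $q\preceq q'$ if $q'-q$ is positive semidefinite. For $v\in H$ put $\hat v(x)=\ip{v,g_x}$, so that $\eta=\hat G$.

\begin{lemma}\label{lem-g}
We have $\sum_x\mu_xg_x=0$ and
\[
\osc(g_x-g_y)=d(x,y)^2/2,\qquad\osc g_x\le\sigma^2/2,\qquad|g_x|\le\sigma,\qquad d\le\bar d.
\]
If $\mu=\delta_0$, then $g_x=u(\cdot,x)$, $E\eta_x\eta_y=u(x,y)+u(y,x)$, $\bar d$ is given by (\ref{dbar}), and
\begin{equation}\label{maxp}
u(x,y)\le u(x,x)\wedge u(y,y).
\end{equation}
\end{lemma}

\Proof The first claim holds because $A\sum\mu_xg_x=0$. Since the rates are balanced, $|v|^2=2\sum_xv(x)Av(x)$. For $v=g_x-g_y$ this gives
\[
d(x,y)^2=2(v(x)-v(y))\le\bar d(x,y)d(x,y).
\]
This $v$ is harmonic off $\{x,y\}$, so its values lie between $v(y)$ and $v(x)$. The bounds on $g_x$ follow from $g_x=\sum_y\mu_y(g_x-g_y)$.

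Let $\mu=\delta_0$. On $V\setminus\{0\}$, $u$ is the inverse of the restriction of $A$. This identifies $g_x$, and polarization gives the covariance. Formula (\ref{dbar}) holds because the $g_x$ span $H$. The Markov property gives $u(x,y)\le u(y,y)$. The same inequality for the transposed rates completes (\ref{maxp}).\qed

It follows that $\|\hat v\|_\infty\le\osc\hat v$ and $\sigma\le\bar\sigma$. The Sudakov--Fernique inequality gives $\gamma\le\bar\gamma$. Clearly $\sigma\le2\gamma$ and $\bar\sigma\le2\bar\gamma$.

When $\mu=\delta_0$, $L_{\tau(t)}$ is a L\'evy process in $t$. Kac's moment formula for the excursions from $0$ gives the standard identity
\begin{equation}\label{lap}
E\exp\Big(\sum_xa_xL^x_{\tau(t)}\Big)=\exp\big(t\,a^T(I-u\diag(a))^{-1}\mathbf 1\big)
\end{equation}
for $a$ small or non-positive; see \cite{EK09}.

We now embed the chain in a continuous process, as in the cable construction of \cite{Lu}, but with directed edges. Put $w_x=\sum_yw_{xy}$. From $x$, run a Walsh Brownian motion with one ray for each $y$ with $w_{xy}>0$, chosen with probability $w_{xy}/w_x$. When it reaches distance one along the ray $y$, start afresh from $y$.

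During a visit to $x$ the radial part satisfies $dR_r=dW_r+w_x\,d\LL^x_r$. Here $W$ is a Brownian motion, and $\LL^x$ increases only during visits to $x$, at times when $R_r=0$. The increase of $\LL^x$ during a visit is exponential with rate $w_x$, and is independent of the next vertex. Hence the $\LL^x$ are the local times of the chain in a different time scale. With
\[
\LL^\mu=\sum_x\mu_x\LL^x,\qquad\theta(t)=\inf\{r:\LL^\mu_r>t\},
\]
we may take $L^x_{\tau(t)}=\LL^x_{\theta(t)}$. Note that $\theta(0)=0$.

On the ray from $x$ to $y$ put $\xi_r=e_y-e_x$ and $Z_r=e_x+R_r\xi_r$. Both have norm at most $\bar\sigma/2$. Define
\[
M_r=\int_0^r\xi\,dW,\qquad N_r=\int_0^r(1-2R)\,\xi\otimes\xi\,dW,\qquad\ip M_r=\int_0^r\xi\otimes\xi\,dr'.
\]
Also put
\[
\Gamma_x=\sum_yw_{xy}(e_y-e_x)\otimes(e_y-e_x),\qquad\Gamma(m)=\sum_x\hat m(x)\Gamma_x,\quad m\in H.
\]
Then $\Gamma_x\succeq0$ and $\sum_x\Gamma_x=I$. By the Cauchy--Schwarz inequality,
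\begin{equation}\label{CS}
|\Gamma(m)v|^2\le\sum_x\hat m(x)^2\,\Gamma_x[v],\qquad\|\Gamma(m)\|_\op\le\|\hat m\|_\infty.
\end{equation}

\begin{lemma}\label{lem-rep}
For all $r\ge0$,
\begin{align}
\LL^x_r-\LL^\mu_r&=\hat M_r(x)-\hat Z_r(x),\label{rep1}\\
\ip M_r&=N_r+\sum_x\LL^x_r\Gamma_x-R_r(1-R_r)\,\xi_r\otimes\xi_r.\label{rep2}
\end{align}
Consequently,
\begin{equation}\label{rep3}
\|\ip M_r-\LL^\mu_rI-N_r-\Gamma(M_r)\|_\op\le\bar\sigma^2.
\end{equation}
\end{lemma}

\Proof Let $f$ be smooth on each ray and continuous at the vertices. It\^o's formula for Walsh Brownian motion \cite{FS} reads
\[
df=f'\,dW+\tfrac12f''\,dr+\sum_{x,y}w_{xy}f'_{xy}(0)\,d\LL^x,
\]
where $f_{xy}$ is the restriction of $f$ to the ray from $x$ to $y$. The linear interpolation of $g_x$ gives (\ref{rep1}). The function $R(1-R)\xi\otimes\xi$ gives (\ref{rep2}). To obtain (\ref{rep3}), substitute (\ref{rep1}) into (\ref{rep2}) and use $|\hat Z_r(x)|\le\osc g_x\le\sigma^2/2$.\qed

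\section{Correction of a random quadratic variation}\label{sec-cor}

In this section intervals are intervals of integers. The dyadic ones are $(i\ell,(i+1)\ell]$ with $\ell\in\{1,2,4,\ldots\}$. Let $Q_1,\ldots,Q_n$ be symmetric operators on $H$, set $Q_j=I$ for all other $j\in\mathbb Z$, and put $F(J)=\sum_{j\in J}(Q_j-I)$. Call the sequence \emph{admissible} if
\[
\|F(J)\|_\op\le\epsilon_0|J|^{1/2}\qquad\mbox{for all intervals }J,
\]
where $\epsilon_0$ is a sufficiently small absolute constant.

For $1\le k\le n$ let $\JJ_k$ be the set of dyadic intervals $J\subset[1,n]\cap(k-18|J|,k-7|J|]$. It contains at most $11$ intervals of each length. Splitting it according to the parity of $\log_2|J|$ gives two families of disjoint intervals.

\begin{lemma}\label{lem-key}
For admissible sequences there are linear maps $\Phi_j:H^n\to H$, $1\le j\le n$, with $\Phi_j$ a continuous function of $Q_1,\ldots,Q_{j-1}$ alone, such that
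\[
\RR(f):=|f|^2-\sum_{j=1}^nQ_j[\Phi_jf]\ge0,\qquad f\in H^n.
\]
Moreover, if $f=v1_{[1,k]}$ with $v\in H$, then
\begin{equation}\label{key}
\RR(f)+\sum_{j=1}^nQ_j[\Phi_jf-f_j]\le C|v|^2+C\sum_{J\in\JJ_k}\frac{|F(J)v|^2}{|J|}.
\end{equation}
\end{lemma}

\Proof Extend $f$ by zero to $\mathbb Z$. We first change the weights in $\sum_j|f_j|^2$ from $I$ to $Q_{j-8}$ by a sequence of local isometries. We then remove the lag $8$.

\emph{Step 1: the weights.} Write $F_p=F((-\infty,p])$. For each dyadic length $\ell$, let $F^\ell$ be the linear interpolation of $p\mapsto F_{p-8\ell}$, $p\in\ell\mathbb Z$. Put $q^\ell_j=I+F^\ell(j)-F^\ell(j-1)$. Then $q^\ell=I$ on $[1,n]$ if $\ell\ge n$, and $q^1_j=Q_{j-8}$.

For $p\in\ell\mathbb Z$ let $\Delta_p=F^\ell(p)-F^{2\ell}(p)$. According as $p/\ell$ is even or odd, this is
\[
F_{p-8\ell}-F_{p-16\ell}\qquad\mbox{or}\qquad F_{p-8\ell}-\tfrac12(F_{p-17\ell}+F_{p-15\ell}).
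\]
So $\Delta_p$ is a combination, with coefficients in $[0,1]$, of the $F(J)$ for the nine dyadic $J\subset(p-17\ell,p-8\ell]$ of length $\ell$.

The \emph{move} at $p$ adds $\delta=\Delta_p/\ell$ to the weights on $J_-=(p-\ell,p]$ and subtracts $\delta$ from those on $J_+=(p,p+\ell]$. We pass from $q^{2\ell}$ to $q^\ell$ in two \emph{rounds} of level $\ell$. The first makes the moves with $p/\ell$ even, and the second makes the others. The moves in a round act on disjoint intervals. Before and after a move, the weights are constant on each of $J_\pm$ and within $C\epsilon_0\ell^{-1/2}$ of $I$.

\emph{Step 2: the isometry attached to a move.} Let $q_\pm$ be the weights before the move and $a_\pm$ the averages of $f$ on $J_\pm$. Put
\[
q=q_-+q_+,\quad b=(q_-^{-1}+q_+^{-1})^{-1},\quad m=q^{-1}(q_-a_-+q_+a_+),\quad a=a_--a_+.
\]
Then $a_\pm=m\mp q^{-1}q_\mp a$ and
\begin{equation}\label{par}
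q_-[a_-]+q_+[a_+]=q[m]+b[a].
\end{equation}
Hence the weighted sum of squares of $f$ on $J_-\cup J_+$ is
\[
\ell q[m]+\ell b[a]+\sum_\pm\sum_{j\in J_\pm}q_\pm[f_j-a_\pm].
\]
Denote quantities after the move by primes, and note that $q'=q$. Define $f'$ by
\[
m'=m,\qquad a'=(b')^{-1/2}b^{1/2}a,\qquad f'_j-a'_\pm=(q'_\pm)^{-1/2}q_\pm^{1/2}(f_j-a_\pm).
\]
This map preserves the weighted sum of squares. It fixes constant functions, and it is the identity if $\delta=0$.

Power series expansions around $I$ show that $b$ and $b'$ both equal $q/4+O(1/\ell)$. Therefore, for $j\in J_\pm$,
\begin{equation}\label{move}
f'_j-f_j=\big(\pm\tfrac12\delta+O(1/\ell)\big)(f_j-a_\pm)+\big(-\tfrac12\delta+O(1/\ell)\big)a.
\end{equation}
Each $O(1/\ell)$ is an operator of norm at most $C/\ell$ that is constant on each of $J_\pm$.

Start with $q^\ell$ for the least dyadic $\ell\ge n$ and perform all the rounds down to level $1$. We obtain a finitely supported $\tilde f$ with
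\begin{equation}\label{iso}
\sum_{j\in\mathbb Z}Q_{j-8}[\tilde f_j]=|f|^2.
\end{equation}

A move at $p$ of level $\ell$ involves only the $Q_i$ with $i\le p-7\ell$. The value at $j$ after a round of level $\ell$ depends on the previous values at indices less than $j+2\ell$, and on one move with $p<j+\ell$. The rounds that follow it have total reach less than $2\ell+4(\ell/2+\ell/4+\cdots)=6\ell$. So $\tilde f_j$ involves moves of level $\ell$ only at points $p<j+7\ell$. Hence it involves only the $Q_i$ with $i<j$.

\emph{Step 3: the size of $\tilde f-f$.} Put $\TV(f)=\sum_j|f_{j+1}-f_j|$, and let $\TT$ be the map of a round of level $\ell$. The operators in (\ref{move}) have norm at most $C\ell^{-1/2}$. The vectors $f_j-a_\pm$ and $a$ are bounded by the variation of $f$ within $J_-\cup J_+$. Summing over the moves gives
\begin{equation}\label{tv}
\TV(\TT f-f)\le C\ell^{-1/2}\TV(f),\qquad|\TT f-f|\le C\TV(f),
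\end{equation}
where $|\cdot|$ is the norm of $\ell^2(\mathbb Z;H)$.

Now let $f=v1_{[1,k]}$. Let $\TT_i$ be the $i$-th round and $\ell_i$ its level, and put $f^0=f$, $f^i=\TT_if^{i-1}$. The first inequality in (\ref{tv}) gives $\TV(f^i)\le C|v|$, and then $\TV(f^{i-1}-f)\le C\ell_i^{-1/2}|v|$. In the identity
\[
\tilde f-f=\sum_i(\TT_i-I)f+\sum_i(\TT_i-I)(f^{i-1}-f),
\]
the second sum therefore has norm at most $C|v|$.

Only moves whose interval contains a jump of $f$ contribute to the first sum. The jump between $0$ and $1$ requires $p=0$, where $\Delta_p=0$. The jump between $k$ and $k+1$ involves at most one move in round $i$, at a point $p$ with $|p-k|<\ell_i$. Let $\Delta^i$ be the corresponding $\Delta_p$, or $0$ if there is none. By (\ref{move}),
\[
|((\TT_i-I)f)_j|\le C\ell_i^{-1}\big(|\Delta^iv|+|v|\big)1_{\{|j-k|\le2\ell_i\}}.
\]
The inner products of the functions $\ell_i^{-1/2}1_{\{|j-k|\le2\ell_i\}}$ decay geometrically away from the diagonal, so their Gram matrix is bounded. The intervals that contribute to $\Delta^i$ belong to $\JJ_k$. Thus
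\begin{equation}\label{ftilde}
|\tilde f-f|^2\le C|v|^2+C\sum_{J\in\JJ_k}\frac{|F(J)v|^2}{|J|},\qquad\TV(\tilde f)\le C|v|.
\end{equation}

\emph{Step 4: removal of the lag.} Put $\rho_j=2I-F((j-8,j])$, so that $\rho_{j-1}+Q_{j-8}=\rho_j+Q_j$. For any $f\in H^n$ define $\varphi_0=0$ and
\[
\Phi_jf=\varphi_j=(\rho_{j-1}+Q_{j-8})^{-1}(\rho_{j-1}\varphi_{j-1}+Q_{j-8}\tilde f_j).
\]
This involves only the $Q_i$ with $i<j$. By (\ref{par}),
\[
\rho_{j-1}[\varphi_{j-1}]+Q_{j-8}[\tilde f_j]=\rho_j[\varphi_j]+Q_j[\varphi_j]+b_j[\tilde f_j-\varphi_{j-1}],
\]
with $0\preceq b_j\preceq2I$. Sum over $j$ and use (\ref{iso}) to get
\begin{equation}\label{deficit}
\RR(f)=\rho_n[\varphi_n]+\sum_{j=1}^nb_j[\tilde f_j-\varphi_{j-1}]+\sum_{j\notin[1,n]}Q_{j-8}[\tilde f_j]\ge0.
\end{equation}
Since $\epsilon_0$ is small, $\|(\rho_{j-1}+Q_{j-8})^{-1}\rho_{j-1}\|_\op\le3/4$. Hence
\[
|\varphi_j-\tilde f_j|\le\tfrac34\big(|\varphi_{j-1}-\tilde f_{j-1}|+|\tilde f_j-\tilde f_{j-1}|\big),
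\]
and $\sum_{j=0}^n|\varphi_j-\tilde f_j|\le C\TV(\tilde f)$. With (\ref{ftilde}) and (\ref{deficit}) this gives (\ref{key}).\qed

\section{Proof of Theorem \ref{th-fin}}\label{sec-fin}

\ProofOf{(i)} Put
\[
s=\kappa_0z,\quad\beta=\gamma+\sigma\sqrt s,\quad\bar\beta=\bar\gamma+\bar\sigma\sqrt s,\quad h=\kappa_1\bar\beta^2,\quad n=\lceil T/h\rceil\le e^z,
\]
where $\kappa_0,\kappa_1$ are large absolute constants. For each of (\ref{up1}) and (\ref{up2}) we discard at most $Cn^2$ exceptional events, each of probability at most $Ce^{-s}$. We choose $\kappa_0$ so that their union has probability at most $e^{-z}$.

Call $[\theta_{j-1},\theta_j]$, with $\theta_j=\theta(jh)$, the $j$-th block. For an interval $J\subset[1,n]$, let $M(J)$ and $N(J)$ be the increments over the blocks in $J$. Put $Q_j=h^{-1}(\ip M_{\theta_j}-\ip M_{\theta_{j-1}})$.

\emph{Step 1: admissibility.} Define $M'$ and $N'$ like $M$ and $N$, except that $\xi_r$ is replaced by $0$ for the rest of block $j$ once $\|\ip M_r-\ip M_{\theta_{j-1}}\|_\op$ reaches $2h$. The quadratic variation of $M'$ over $J$ is at most $2h|J|I$. By Lemmas \ref{lem-gauss} and \ref{lem-rank}, outside exceptional events,
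\begin{equation}\label{good}
\|\widehat{M'(J)}\|_\infty+\|N'(J)\|_\op\le C\bar\beta\sqrt{h|J|}\qquad\mbox{for all }J.
\end{equation}
Let $\Omega_0$ be the event (\ref{good}). If the level $2h$ were reached in some block on $\Omega_0$, then (\ref{rep3}) and (\ref{CS}) would give $2h\le h+C\bar\beta\sqrt h+2\bar\sigma^2$. This is false for large $\kappa_1$.

So on $\Omega_0$ we have $M'=M$ and $N'=N$ up to time $\theta_n$. By (\ref{rep3}),
\begin{equation}\label{FJ}
\|hF(J)-N(J)-\Gamma(M(J))\|_\op\le2\bar\sigma^2.
\end{equation}
Thus $(Q_j)$ is admissible on $\Omega_0$ if $\kappa_1$ is large. We now fix $\kappa_1$.

\emph{Step 2: the coupling.} Define $\Phi_j$ by Lemma \ref{lem-key} if $(Q_1,\ldots,Q_{j-1},I,\ldots,I)$ is admissible, and as $0$ otherwise. It is known at time $\theta_{j-1}$. Let $U$ be the $H^n$-valued martingale with $U_0=0$ and
\[
d\ip{U_r,f}=h^{-1/2}\ip{\Phi_jf,dM_r}\qquad\mbox{in block }j,
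\]
stopped at $\theta_n\wedge\inf\{r:\|\ip U_r\|_\op>1\}$. On $\Omega_0$ it runs until $\theta_n$, and $(I-\ip U_\infty)[f]=\RR(f)$.

Let $G'$ be an independent standard normal vector in $H^n$. By Lemma \ref{lem-gauss},
\[
(G_1,\ldots,G_n)=U_\infty+(I-\ip U_\infty)^{1/2}G'
\]
is standard normal. Take a standard Brownian motion $\mathbf B$ in $H$ with $\mathbf B_{kh}=\sqrt h\,(G_1+\cdots+G_k)$ for $k\le n$, and put $B_t=\hat{\mathbf B}_t$.

Let $D_k=\mathbf B_{kh}-M_{\theta_k}$. Realize $G'$ as the increment of an independent Brownian motion over $[\theta_n,\theta_n+1]$. Then $D_k$ is the terminal value of a continuous local martingale. Let $\Theta_k$ be its total quadratic variation. On $\Omega_0$, $\Theta_k[v]$ is $h$ times the left side of (\ref{key}). By (\ref{key}), (\ref{FJ}) and (\ref{CS}),
\[
\Theta_k[v]\le C|v|^2\Big(h+\max_x\sum_{J\in\JJ_k}\frac{\ip{M'(J),g_x}^2}{h|J|}\Big)+C\sum_{J\in\JJ_k}\frac{|N'(J)v|^2}{h|J|}.
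\]

Let $\JJ$ be one of the two disjoint families in $\JJ_k$, and let $m=|\JJ|\le Cz$. The vector $(M'(J)/\sqrt{h|J|})_{J\in\JJ}$ is the terminal value of a martingale in $H^m$ with quadratic variation at most $2I$. For independent copies $\eta^i$ of $\eta$, Chevet's inequality gives
\[
E\max_x\Big(\sum_{i\le m}(\eta^i_x)^2\Big)^{1/2}\le C(\gamma+\sigma\sqrt m).
\]
The corresponding seminorm on $H^m$ is $\sigma$-Lipschitz. By Lemma \ref{lem-gauss}, the maximum in the bound for $\Theta_k$ is at most $C\beta^2$ outside exceptional events. On the remaining event $\Omega_1\subset\Omega_0$ we have, for all $k$ and $v$,
\begin{equation}\label{theta}
\Theta_k[v]\le C\bar\beta^2|v|^2+C\sum_{J\in\JJ_k}\frac{|N'(J)v|^2}{h|J|}.
\end{equation}

\emph{Step 3: the uniform norm.} The martingale with terminal value $(N'(J)v/\sqrt{h|J|})_{J\in\JJ}$ has a block diagonal quadratic variation. Since $|\ip{\xi,v}|\le\osc v$, its norm is at most $2(\osc v)^2$. Since $|\xi|\le\bar\sigma/2$, its trace is at most $m\bar\sigma^2|v|^2$.

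Take $v=g_x-g_y$ and write $d=d(x,y)$, so that $|v|=d$ and $\osc v=d^2/2$. Let $s'\ge1$. By Lemma \ref{lem-mix} and (\ref{theta}),
\[
P\big(\Omega_1,\ \Theta_k[v]>C(\bar\beta^2d^2+s'd^4)\big)\le2e^{-s'}.
\]
The exponential inequality for continuous martingales now gives
\[
P\big(\Omega_1,\ |\hat D_k(x)-\hat D_k(y)|>C(\bar\beta d\sqrt{s'}+d^2s')\big)\le4e^{-s'}.
\]
By Lemma \ref{lem-chain}, $\|\hat D_k\|_\infty\le\osc\hat D_k\le C\beta\bar\beta$ outside exceptional events.

\emph{Step 4: other seminorms.} Apply Lemma \ref{lem-rank} conditionally on the past at the start of $J$. It shows that $\exp\big(c\|N'(J)\|_\op^2/(\bar\gamma^2h|J|)\big)$ has conditional mean at most $2$. The product of these variables over $J\in\JJ$ has mean at most $2^m$. Hence, by (\ref{theta}), $\Theta_k\preceq C\bar\gamma^2sI$ outside exceptional events.

Stop the martingale that defines $D_k$ when this bound is first violated, and apply Lemma \ref{lem-gauss}. Since $\|\hat v\|\le2|v|E\|\eta\|$, we get $\|\hat D_k\|\le Cs\bar\gamma E\|\eta\|$ outside exceptional events.

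\emph{Step 5: intermediate times.} By (\ref{rep1}), $\EE_t=\hat M_{\theta(t)}-\hat{\mathbf B}_t-\hat Z_{\theta(t)}$. By Lemma \ref{lem-gauss}, outside exceptional events, the oscillations of $\hat M'$ over each block and of $\hat{\mathbf B}$ over each $[(j-1)h,jh]$ are at most $C\sqrt h\,\beta$ in the uniform norm. In a general seminorm they are at most $C\sqrt{hs}\,E\|\eta\|$. The same bounds hold for $\hat Z$, since $|Z|\le\bar\sigma$. As $\sqrt h\le C\bar\beta\le C\bar\gamma\sqrt s$, (\ref{up1}) and (\ref{up2}) follow.\qed

\ProofOf{(ii)} Local times increase. Hence, for every coupling,
\[
2\sup_{t\le T}\|\EE_t\|_\infty\ge\Psi:=\max_x\sup_{t\le t'\le T}\big(B_t(x)-B_{t'}(x)-(t'-t)\big).
\]
The variable $\max_x(-\eta_x)$ is non-negative, with mean $\gamma/2$ and variance at most $\sigma^2\le4\gamma^2$. By the Paley--Zygmund inequality it exceeds $\gamma/4$ with probability at least $c$. Taking $t=0$ and $t'=\gamma^2/64$ gives $P(\Psi\ge\gamma^2/64)\ge c$. This suffices when $z_T$ is at most an absolute constant.

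For larger $z_T$, choose $x$ with $a=E\eta_x^2\in[\sigma^2/4,\sigma^2]$. There are at least $e^{z_T/2}$ disjoint intervals of length $\ell=az_T/8$ in $[0,T]$. On each, independently, $B(x)$ decreases by $2\ell$ with probability at least $e^{-z_T/3}$. Therefore
\begin{equation}\label{low}
P(\Psi\ge\sigma^2z_T/32)\ge1-\exp(-e^{z_T/6}).
\end{equation}
The larger of the two lower bounds proves (ii).\qed

\section{Markov chains with arbitrary asymmetry}\label{sec-all}

Here $\bar\sigma$ may be much larger than $\sigma$. We replace the norm of $H$ by one in which the jumps are small. It comes from the next lemma, a form of the determinant bound in \cite{MNT}.

\begin{lemma}\label{lem-fact}
Let $K$ be an invertible $m\times m$ matrix whose minors all have absolute value at most $1$. There is a positive definite $\Lambda$ such that $\max_ia_i^2\le\Lambda[a]$ for all $a\in\mathbb R^m$, and $\Lambda[a]\le C\log^2(2m)$ for each column $a$ of $K$.
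\end{lemma}

\Proof By \cite{LSS}, the least value of $\max_i|b_i|\max_j|c_j|$ over Euclidean factorizations $K_{ij}=\ip{b_i,c_j}$ equals the largest trace norm of $\diag(p)^{1/2}K\diag(p')^{1/2}$ over probability vectors $p,p'$.

The squares of the $k\times k$ minors of the latter matrix sum to at most $(k!)^{-2}$. By the Cauchy--Binet formula, this sum is the $k$-th elementary symmetric function of the squared singular values. So the $k$-th singular value is at most $(k!)^{-1/k}\le e/k$. We may thus take $|b_i|\le1$ and $|c_j|\le C\log(2m)$. Put $\Lambda[a]=\min\{|c|^2:\ip{b_i,c}=a_i\mbox{ for all }i\}$.\qed

\ProofOf{Theorem \ref{th-all}} By scaling assume $\sigma=1$, so that $u(x,x)\le1/2$. Let $n$ be the least power of $2$ with $n\ge T\vee2$. Put $s=\kappa_0z$. We discard at most $e^{Cz}$ exceptional events, each of probability at most $e^{Cz-s}$, and choose the absolute constant $\kappa_0$ accordingly.

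\emph{Step 1: the norm.} Lemma \ref{lem-fact} applies to the matrix $(1_{\{j\le k\}})_{j,k\le n}$, whose minors are $0$ or $\pm1$.

It also applies to $u$ on $V\setminus\{0\}$. Indeed, a square submatrix factors as $u_{I,J}=\Pi u_{J,J}$, where $\Pi$ is the substochastic matrix of first entrance probabilities into $J$. We have $|\det\Pi|\le1$. By successive Schur complements, $\det u_{J,J}$ is a product of diagonal entries of Green functions with additional killing, so it lies in $(0,1]$.

We obtain positive operators $\Lambda_1$ on $\mathbb R^n$ and $\Lambda_2$ on $H$ with
\[
\max_ja_j^2\le\Lambda_1[a],\qquad(\osc v)^2+|v|^2\le\Lambda_2[v],\qquad\Lambda_1[1_{[1,k]}]+\Lambda_2[g_x]\le Cz^2.
\]
Put $\Lambda=\Lambda_1\otimes\Lambda_2$ on $H^n$ and $f_{k,x}=g_x1_{[1,k]}$. Then
\[
\Lambda\succeq I/n,\qquad\Lambda^{-1}[\delta_j\otimes\xi_r]\le1,\qquad\Lambda[f_{k,x}]\le Cz^4.
\]

\emph{Step 2: the quadratic variation.} Fix $0<a\le1$ and use the $n$ blocks $[\theta((j-1)a),\theta(ja)]$. At their endpoints $R=0$ and $Z=0$. Let $\mathbf M_a\in H^n$ be the vector of increments of $M$. By (\ref{rep1}),
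\[
\ip{\mathbf M_a,f_{k,x}}=L^x_{\tau(ka)}-ka.
\]
The $f_{k,x}$ span $H^n$. Hence the sum of independent copies of $\mathbf M_a$ and $\mathbf M_{a'}$ has the law of $\mathbf M_{a+a'}$.

Let $\mathbf Q$ and $\mathbf N$ be the block diagonal operators formed by the increments of $\ip M$ and $N$. Let $\ell_j(x)+a$ be the increment of $\LL^x$ over block $j$. By (\ref{rep2}),
\[
\mathbf Q-aI=\mathbf N+\sum_x\diag(\ell(x))\otimes\Gamma_x.
\]
Let $\epsilon\in\{1,1/2,1/4,\ldots,1/n\}$. Apply Lemma \ref{lem-trace} to $\pm\epsilon\Lambda^{-1/2}\mathbf N\Lambda^{-1/2}$ with $K=sI$. Outside exceptional events,
\[
\pm\mathbf N\preceq\tfrac12\epsilon\mathbf Q+(s/\epsilon)\Lambda.
\]

For fixed $x$ the $\ell_j(x)$ are independent, and (\ref{lap}) gives $\log Ee^{\lambda\ell_j(x)}\le a\lambda^2$ for $|\lambda|\le1$. For independent symmetric matrices $Y_j$ and a fixed symmetric $K$, Lieb's theorem gives \cite{Tr}
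\[
E\tr\exp\Big(\sum_jY_j-K\Big)\le\tr\exp\Big(\sum_j\log Ee^{Y_j}-K\Big).
\]
Use this with $Y_j=\pm\epsilon\ell_j(x)P_j$, where $P_j=\Lambda_1^{-1/2}\delta_j\delta_j^T\Lambda_1^{-1/2}\preceq I$, and $K=sI+a\epsilon^2\Lambda_1^{-1}$. Outside exceptional events,
\[
\pm\diag(\ell(x))\preceq\epsilon aI+(s/\epsilon)\Lambda_1.
\]
Since $\sum_x\Gamma_x=I\preceq\Lambda_2$, it follows that
\[
\pm(\mathbf Q-aI)\preceq\tfrac12\epsilon\mathbf Q+\epsilon aI+(2s/\epsilon)\Lambda.
\]
The case $\epsilon=1$ gives $\mathbf Q\preceq4aI+4s\Lambda$. So the right side is at most $3\epsilon aI+(4s/\epsilon)\Lambda$. Round $\epsilon/3$ down to a power of $2$, or use the value $1/n$ and $\Lambda\succeq I/n$ when $\epsilon<3/n$. With $\Lambda_*=24s\Lambda$ this gives
\begin{equation}\label{alleps}
\pm(\mathbf Q-aI)\preceq\epsilon aI+\epsilon^{-1}\Lambda_*\qquad\mbox{for all }0<\epsilon\le1.
\end{equation}

\emph{Step 3: square roots.} Put
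\[
\Sigma_a=a\Lambda_*^{-1}+4I,\qquad\Delta=\Lambda_*^{-1/2}(\mathbf Q-aI)\Lambda_*^{-1/2}.
\]
Then $4I\preceq\Sigma_a\preceq(n+4)I$. On the event (\ref{alleps}) we have $\pm\Delta\preceq\Sigma_a/2$, and $\pm\Delta\preceq\lambda^{-1/2}(\Sigma_a+\lambda)$ for all $\lambda>0$. Use the identity
\[
\Sigma_a^{1/2}-(\Sigma_a-\Delta)^{1/2}=\frac1\pi\int_0^\infty\sqrt\lambda\,(\Sigma_a+\lambda)^{-1}\Delta(\Sigma_a-\Delta+\lambda)^{-1}\,d\lambda.
\]
The integrand has norm at most $\min\{2/(4+\lambda),(n+4)\lambda^{-3/2}\}$. Therefore
\begin{equation}\label{sqrt}
\|\Sigma_a^{1/2}-(\Sigma_a-\Delta)^{1/2}\|_\op\le Cz.
\end{equation}

\emph{Step 4: the coupling.} As in \cite{Zh,EMZ}, we compare with a Gaussian vector gradually, using the Gaussian part already constructed. Take independent copies $\mathbf M_a$ for $a=1/n,2/n,4/n,\ldots,1/2$, and one more copy $\mathbf M'_{1/n}$. Their sum $\mathbf M$ has the law of $\mathbf M_1$. Let $\Xi_{1/n}$ be independent of them, centered normal with covariance $\Sigma_{1/n}\preceq5I$.

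Given $\Xi_a$, stop the martingale with terminal value $\Lambda_*^{-1/2}\mathbf M_a$ when its quadratic variation first fails to be $\preceq\Sigma_{2a}$. Call the stopped martingale $U$, and put
\[
\Xi_{2a}=U_\infty+(\Sigma_{2a}-\ip U_\infty)^{1/2}\Sigma_a^{-1/2}\Xi_a.
\]
By Lemma \ref{lem-gauss} and induction, $\Xi_{2a}$ is centered normal with covariance $\Sigma_{2a}$. On the event (\ref{alleps}) no stopping occurs, and
\[
\Xi_{2a}-\Xi_a-\Lambda_*^{-1/2}\mathbf M_a=\big((\Sigma_a-\Delta)^{1/2}-\Sigma_a^{1/2}\big)\Sigma_a^{-1/2}\Xi_a=:D_a.
\]
On an enlarged space write $\Xi_1=\Lambda_*^{-1/2}G+2G'$, with $G,G'$ independent standard normal vectors in $H^n$. Then
\[
\Lambda_*^{-1/2}(\mathbf M-G)=\Lambda_*^{-1/2}\mathbf M'_{1/n}-\Xi_{1/n}+2G'-\sum_aD_a.
\]

Take the inner product with $\Lambda_*^{1/2}f_{k,x}$, whose norm is at most $Cz^{5/2}$. Outside exceptional events, the first term contributes at most $1+L^x_{\tau(1)}\le Cz$, and the next two contribute at most $Cz^3$. Since $\Xi_a$ is independent of the $\Delta$ of its step, (\ref{sqrt}) shows that each $D_a$ contributes at most $Cz^4$. There are $\log_2n\le Cz$ of them. Thus $|\ip{\mathbf M-G,f_{k,x}}|\le Cz^5$ for all $k,x$.

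Extend $\mathbf M$ to a path of the chain, and the partial sums of $G$ to a Brownian motion, using their conditional laws. Outside exceptional events, $L^x_{\tau(t)}$ and $B_t(x)$ vary by at most $Cz$ between consecutive integers. This completes the proof.\qed

\section{Markov processes with an infinite state space}\label{sec-inf}

Constants may now depend on the process. Let $V\subset S$ be finite and contain $0$. The time change of $X$ by the inverse of $\sum_{x\in V}L^x$ is an irreducible chain on $V$ whose occupation times are the $L^x$. Since $EL^x_{\tau(1)}=1$, counting measure is invariant for it, so its rates are balanced. The results above therefore apply with $\mu=\delta_0$. We always include a fixed point $x_1\ne0$ in $V$, so that its $d$-diameter is bounded below.

\medskip
\ProofOf{Theorem \ref{th-main}} The metric $\bar d$ of $V$ is at most that of $S$. By (\ref{hyp}) and the Sudakov--Fernique inequality, the constant $\bar\gamma$ of $V$ is at most $E\osc\zeta<\infty$. In particular $\eta$ is bounded.

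Fix an integer $T$ and $z\ge\log(3+T/d(0,x_1)^2)$. Apply Theorem \ref{th-fin}(i) along sets $V\uparrow S$. The marginal laws are fixed. So along a subsequence the couplings converge, in the sense of finite dimensional distributions indexed by $x\in S$ and rational $t\le T$.

For finitely many $t$ and $\nu_i$, the events in (\ref{up1}) and (\ref{up2}) are open, so the bounds hold in the limit. By monotone convergence and right continuity in $t$, both bounds hold on $S$. By Fernique's theorem, $E\|\eta\|<\infty$ whenever $\|\eta\|<\infty$ a.s. In that case $\sup_{t\le T}\|B_t\|<\infty$ a.s., by L\'evy's inequality. Letting $z\to\infty$ shows that $\sup_{t\le T}\|L_{\tau(t)}-t\|<\infty$ a.s.

Both processes have stationary independent increments. Use independent couplings on consecutive intervals of lengths $T_k=2^{2^k}$, with $z=C2^k$ on the $k$-th. By the Borel--Cantelli lemma, the error made on that interval is $O(2^k)$ a.s. For $t$ in the $k$-th interval, the total error is $O(\sum_{i\le k}2^i)=O(\log t)$.

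The last assertion of the theorem follows from (\ref{low}) with $V=\{0,x_1\}$.\qed

\ProofOf{Theorem \ref{th-gen}} Let $\sigma<\infty$ be the diameter of $S$ and write $d=d(x,y)$. By (\ref{maxp}),
\[
|u(x,x)-u(y,y)|\le d^2/2,\qquad0\le u(x,x)u(y,y)-u(x,y)u(y,x)\le\sigma^2d^2/4.
\]
For $a=\lambda(\delta_x-\delta_y)$, the exponent in (\ref{lap}) is $t\lambda^2d^2/(2\det(I-u\diag(a)))$. The determinant has modulus at least $1/2$ in the complex disc $|\lambda|\le1/(2\sigma d)$, so (\ref{lap}) holds there. For $T\ge4\sigma^2$, Doob's inequality with $\lambda=\pm1/(d\sqrt T)$ gives
\[
P\Big(\sup_{t\le T}|L^x_{\tau(t)}-L^y_{\tau(t)}|>sd\sqrt T\Big)\le2e^{1-s}.
\]
The same bound holds for $B$.

Chain along nets of mesh $2^{-i}/T$, $i\ge0$, taking $s=C(i+\log T)$ at step $i$. For large $T$, with probability at least $1-1/T$, both fields at each $x\in S$ are within $1$ of their values at a common point of the first net, uniformly in $t\le T$. That net has $O(T^p)$ points. Apply Theorem \ref{th-all} to it with $z=C\log T$. The resulting error on $S$ is $O(\log^5T)$ with probability at least $1-2/T$. Now concatenate as in the previous proof.\qed

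\ProofOf{Corollary \ref{cor-levy}} The $q$-potential density is
\[
u^q(x,y)=\frac1{2\pi}\int\frac{e^{i\lambda(x-y)}}{q+\psi(\lambda)}\,d\lambda.
\]
We have ${\rm Re}\,\psi>0$ off the origin and ${\rm Re}\,\psi(\lambda)\ge c\lambda^2$ near it. The differences $u^q(0,0)-u^q(x,0)$ and $u^q(0,0)-u^q(0,x)$ are non-negative, and their sum stays bounded as $q\to0$. By recurrence $u^q(0,0)\to\infty$. Hence $EL^x_{\tau(1)}=\lim_{q\to0}u^q(0,x)/u^q(0,0)=1$, so the occupation densities have our normalization. Also
\[
u(x,y)=\lim_{q\to0}\Big(u^q(x,y)-\frac{u^q(x,0)u^q(0,y)}{u^q(0,0)}\Big).
\]

Let $a,b$ be finitely supported with sum zero, and write $\tilde a(\lambda)=\sum a_xe^{i\lambda x}$. The subtracted term makes no contribution to $a^Tub$ in the limit. Therefore
\[
a^Tub=\frac1{2\pi}\int\frac{\tilde a\,\overline{\tilde b}}{\psi}\,d\lambda,\qquad E\Big(\sum_xb_x\eta_x\Big)^2=\frac1\pi\int|\tilde b|^2\,\frac{{\rm Re}\,\psi}{|\psi|^2}\,d\lambda.
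\]
In (\ref{dbar}) we may assume that $b$ has sum zero, by changing $b_0$. The Cauchy--Schwarz inequality then gives
\[
\bar d(x,y)^2\le\frac2\pi\int\frac{1-\cos\lambda(x-y)}{{\rm Re}\,\psi(\lambda)}\,d\lambda.
\]
The right side is the increment variance of a Gaussian process $\zeta$. It is $O((\log1/|x-y|)^{-1-\delta})$, so $\zeta$ is continuous by Dudley's theorem. Hence $\eta$ and $B$ are continuous, and so are the local times \cite{Ba,EK07}.

Apply Theorem \ref{th-main} to the rationals in $[-a,a]$. Finally, if $t=L^0_s$, then $L^x_{\tau(t-)}\le L^x_s\le L^x_{\tau(t)}$.\qed

\ProofOf{Corollary \ref{cor-perm}} We have
\[
\det(I+(u+\kappa)\diag(a))=\det(I+u\diag(a))\big(1+\kappa\,a^T(I+u\diag(a))^{-1}\mathbf 1\big).
\]
With (\ref{lap}) this gives the following identity of \cite{EK09}. Given $Y_0=t$, $Y$ has the law of $L_{\tau(t)}+Y'$, where $Y'$ is an independent $\alpha$-permanental process with kernel $u$.

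Use (\ref{up1}) on $S$, with $T=t$, with $3z$ in place of $z$, and with $\eta=B_t/\sqrt t$. Put $\beta=\gamma+\sigma\sqrt z$. By Gaussian concentration, $\sup\eta^2\le C\beta^2$ with probability at least $1-e^{-3z}$. It remains to prove the same for $Y'$, with a constant depending only on $\alpha$.

By infinite divisibility, $Y'$ is dominated by a sum of $\lceil2\alpha\rceil$ processes of index $1/2$. So assume $\alpha=1/2$. As in \cite{MR13}, $(Y'_x,Y'_y)$ has the law of $(\chi_x^2/2,\chi_y^2/2)$, where $\chi$ is a centered normal pair with variances $u(x,x),u(y,y)$ and covariance $(u(x,y)u(y,x))^{1/2}$. By (\ref{maxp}),
\[
E(\chi_x-\chi_y)^2\le d(x,y)^2/2+|u(x,y)-u(y,x)|\le d(x,y)^2.
\]
Apply Lemma \ref{lem-chain} to $\sqrt{Y'}$ on finite subsets of $S$, and use $Y'_0=0$.\qed

\section{Appendix}

\subsection{Inequalities for continuous martingales}

Martingales in this subsection are continuous local martingales in Euclidean spaces, started at $0$. The first lemma is the classical completion of the quadratic variation.

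\begin{lemma}\label{lem-gauss}
Suppose that $\ip U_\infty\preceq\Sigma$, with $\Sigma$ deterministic, and let $G$ be an independent standard normal vector. Then $U_\infty+(\Sigma-\ip U_\infty)^{1/2}G$ is centered normal with covariance $\Sigma$. If $\Sigma=bI$ and $p$ is a seminorm with $p(v)\le p_*|v|$, then
\[
P\Big(\sup_rp(U_r)>\sqrt b\,\big(Ep(G)+p_*\sqrt{2s}\big)\Big)\le2e^{-s}.
\]
\end{lemma}

\Proof The martingale $\exp(i\ip{v,U}+\frac12\ip U[v])$ is bounded, so it has mean one. This proves the first claim. For the second, stop $U$ when $p(U)$ reaches the stated level. Given $U$, the added term is symmetric. So with conditional probability at least $1/2$, adding it does not decrease $p$. Now use Gaussian concentration.\qed

The next lemma uses the method of mixtures; see \cite{PLS}.

\begin{lemma}\label{lem-mix}
If $\ip U_\infty\preceq aI$ and $\tr\ip U_\infty\le b$, then $P(|U_\infty|^2>2b+4as)\le e^{-s}$.
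\end{lemma}

\Proof Write $Q=\ip U_\infty$. Average the inequality $E\exp(\ip{v,U_\infty}-\frac12Q[v])\le1$ over a centered normal $v$ with covariance $a^{-1}I$. This gives
\[
E\Big[\det(I+Q/a)^{-1/2}\exp\big(\tfrac12(Q+aI)^{-1}[U_\infty]\big)\Big]\le1.
\]
The variable in brackets is at least $\exp(|U_\infty|^2/(4a)-b/(2a))$.\qed

The following is a continuous version of the trace exponential bounds in \cite{Tr}.

\begin{lemma}\label{lem-trace}
Let $Y_r$ be a predictable symmetric matrix with $\int\|Y_r\|_\op^2\,dr<\infty$ a.s., and let $K$ be a fixed symmetric matrix. With probability at least $1-\tr e^{-K}$,
\[
\int Y\,dW\preceq K+\tfrac12\int Y^2\,dr.
\]
\end{lemma}

\Proof In an eigenbasis of a symmetric matrix $D$ with eigenvalues $\lambda_i$,
\[
\frac{d^2}{d\epsilon^2}\tr e^{D+\epsilon Y}\Big|_{\epsilon=0}=\sum_{i,j}Y_{ij}^2\frac{e^{\lambda_i}-e^{\lambda_j}}{\lambda_i-\lambda_j}\le\sum_{i,j}Y_{ij}^2\frac{e^{\lambda_i}+e^{\lambda_j}}2=\tr(e^DY^2).
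\]
By It\^o's formula, $\tr\exp(-K+\int_0^rY\,dW-\frac12\int_0^rY^2dr')$ is a supermartingale. If the asserted inequality fails, its terminal value exceeds $1$.\qed

\subsection{Two consequences of the majorizing measure theorem}

We use Talagrand's theorem \cite{Ta} in the following form. There are sets $V_k\subset V$ with $|V_0|=1$, $|V_k|\le2^{2^k}$ and $V_k=V$ for large $k$, such that
\begin{equation}\label{mm}
\max_x\sum_{k\ge0}2^{k/2}d(x,V_k)\le C\gamma.
\end{equation}
The same holds, with other sets, for $\bar d$ and $\bar\gamma$.

The next lemma is a martingale analogue of the dimension-free bounds of Rudelson type in \cite{vH}.

\begin{lemma}\label{lem-rank}
Let $\phi$ be predictable, with $|\phi|\le1$ and $\int\phi^2\,\xi\otimes\xi\,dr\preceq bI$. For $s\ge1$,
\[
P\Big(\Big\|\int\phi\,\xi\otimes\xi\,dW\Big\|_\op>C(\bar\gamma+\bar\sigma\sqrt s)\sqrt b\Big)\le Ce^{-s}.
\]
\end{lemma}

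\Proof Take the sets $V_k$ for $\bar d$. Let $H_k$ be the span of the $e_x-e_y$ with $x,y\in V_0\cup\cdots\cup V_k$. Let $P_k$ be the orthogonal projection onto $H_k\ominus H_{k-1}$, and put $K=sI+\sum_{k\ge1}2^kP_k$. Since $\dim H_k\le2\cdot2^{2^k}$, we have $\tr e^{-K}\le Ce^{-s}$. Also
\[
|P_k(e_y-e_x)|\le\bar d(x,V_{k-1})+\bar d(y,V_{k-1}).
\]
By (\ref{mm}), $K[\xi_r]\le C\bar\beta^2$, where $\bar\beta=\bar\gamma+\bar\sigma\sqrt s$.

Apply Lemma \ref{lem-trace} to $Y=\pm\lambda\phi K^{1/2}(\xi\otimes\xi)K^{1/2}$, for which $\int Y^2dr\preceq C\lambda^2\bar\beta^2bK$. Multiplying on both sides by $K^{-1/2}$, we get
\[
\pm\lambda\int\phi\,\xi\otimes\xi\,dW\preceq(1+C\lambda^2\bar\beta^2b)I
\]
with probability at least $1-Ce^{-s}$. Take $\lambda=1/(\bar\beta\sqrt b)$.\qed

\begin{lemma}\label{lem-chain}
Let $\Omega$ be an event and $(U_x)_{x\in V}$ random variables such that
\[
P\big(\Omega,\ |U_x-U_y|>a\,d(x,y)\sqrt{s'}+a'd(x,y)^2s'\big)\le4e^{-s'}
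\]
for all $x,y$ and $s'\ge1$. Then for $s\ge1$ and $\beta=\gamma+\sigma\sqrt s$,
\[
P\big(\Omega,\ \osc U>C(a\beta+a'\beta^2)\big)\le e^{-s}.
\]
\end{lemma}

\Proof Let $\pi_kx$ be a point of $V_k$ nearest to $x$, and let $k_0$ be least with $2^{k_0}\ge s$. Use the hypothesis with $s'=8\cdot2^k$ for all pairs in $V_k\times V_{k+1}$, $k\ge k_0$, and with $s'=8\cdot2^{k_0}$ for all pairs in $V_{k_0}$. The probability that one of these bounds fails on $\Omega$ is at most $8\sum_{k\ge k_0}(8e^{-8})^{2^k}\le e^{-s}$.

By (\ref{mm}), the numbers $2^{k/2}d(\pi_kx,\pi_{k+1}x)$ have sum at most $C\gamma$, so their squares have sum at most $C\gamma^2$. Pairs in $V_{k_0}$ are at distance at most $\sigma$. Adding the bounds along the chains proves the lemma.\qed

\end{document}
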